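\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\RP}{\mathbf{RP}}

\title{\bf Random Wirings and the Inapproximability of TSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that, unless $\NP=\RP$, the metric Traveling Salesman Problem cannot be approximated in polynomial time within $32/31$, and its asymmetric version cannot be approximated within $19/18$. The previous bounds were $111/110$ (Nagda, Raghavan and Thakurta) and $75/74$ (Karpinski, Lampis and Schmied). Those bounds assume only $\mathbf P\ne\NP$, whereas our reductions are randomized. We replace the amplifiers of earlier reductions by a sparser random wiring, and analyze the wiring together with the underlying PCP in a single first moment computation.
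\end{abstract}

\section{Introduction}

In the metric \textbf{Traveling Salesman Problem (TSP)} we are given cities whose distances obey the triangle inequality, and we look for a shortest closed route through all of them. In the asymmetric version (ATSP), distances may depend on the direction. The approximation threshold is unknown for both problems. For TSP, the ratio $3/2$ of Christofides~\cite{C76} and Serdyukov~\cite{S78} was lowered by a very small constant by Karlin, Klein and Oveis Gharan~\cite{KKO21}. For ATSP, Svensson, Tarnawski and V\'egh~\cite{STV20} obtained the first constant ratio, and a ratio below $15$ is now known~\cite{V26}.

The known lower bounds are far smaller: $111/110$ for TSP and $75/74$ for ATSP. We raise them to $32/31$ and $19/18$ (Theorems~\ref{thm:tsp} and~\ref{thm:atsp}). In both cases the excess over $1$ grows by a factor of more than $3.5$. Our reductions use randomness, so the results assume $\NP\neq\RP$. All numerical estimates in the proofs can be checked with a pocket calculator.

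Hardness of approximation for TSP goes back to Papadimitriou and Yannakakis~\cite{PY93}, and the first explicit constant is due to Engebretsen~\cite{E03}. Papadimitriou and Vempala~\cite{PV06} proved the bounds $220/219$ for TSP and $117/116$ for ATSP. Lampis~\cite{L14} improved the former to $185/184$. Karpinski, Lampis and Schmied~\cite{KLS15} reached $123/122$ and $75/74$ using bi-wheels, a variant of the amplifiers of Berman and Karpinski~\cite{BK01}. Within their framework, the symmetric bound was raised to $117/116$ by Chleb\'ik and Chleb\'ikov\'a~\cite{CC22}, who used weighted amplifiers, and to $111/110$ by Nagda, Raghavan and Thakurta~\cite{NRT25}, who found a better equation gadget by automated search.

Our closest predecessor is~\cite{KLS15}. From there we take the gadgets that can be traversed in two ways, and the idea that the edges between such gadgets carry the value of a literal at no extra cost. Forced edges come from~\cite{PV06,L14,KLS15}. Our PCP is H\aa stad's test~\cite{H01}, run on the layered Label Cover of Dinur, Guruswami, Khot and Regev~\cite{DGKR05}. Counting arguments for random matchings are classical~\cite{B88} and also underlie amplifiers. Union bounds over a randomly sparsified hard instance were used by Trevisan~\cite{T01} and, in a refined form, by Buhai et al.~\cite{BGH26}.

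\textbf{Overview:} We reduce from linear equations modulo $2$ with three variables each. An amplifier guarantees that a tour never profits from giving different values to the occurrences of a variable. In~\cite{KLS15} this guarantee costs three consistency gadgets for each connection to an equation. We use one gadget for each connection and join these gadgets at random. Inconsistent tours can now profit, and we bound their profit by counting.

A tour may treat some variables almost consistently and others almost at random. Variables of the first kind create violated equations, and those of the second kind are unlikely to fit the random wiring. To rule out mixtures, we need equations in which every large set of variables contains its fair share of equations. Sections~\ref{sec:wiring} and~\ref{sec:pattern} carry out this argument for an abstract problem. They reduce its analysis to inequalities for polynomials in two real variables.

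Sections~\ref{sec:tsp} and~\ref{sec:atsp} realize the abstract problem in TSP and ATSP. The equation gadgets are very small. In the symmetric case an equation is one vertex that need not be visited. In the asymmetric case it is one forced edge through which all three literals pass.

\section{Preliminaries}

We describe an instance by a graph or digraph with positive edge lengths and a set of vertices called \emph{cities}. The distance between two cities is the length of a shortest path. Accordingly, a \emph{tour} is a connected multiset of edges that touches every city and gives every vertex even degree. In the directed case, every vertex must have equal indegree and outdegree.

A \emph{forced edge} of length $w$ is a path of $k$ pieces of length $w/k$ whose inner vertices are cities. In a digraph, each piece can be used in both directions. A tour misses at most one piece, and we can add that piece twice (once in each direction) at cost $2w/k$. We take $k$ to be a large constant and ignore this error, since our final inequalities are strict. A forced edge then costs at least $w$. It costs at least $2w$ if its multiplicity, or in a digraph its net flow, is even.

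A \emph{literal} is a Boolean variable or its negation, and $\bar\ell$ is the negation of $\ell$. A \emph{system} is a list of $m$ equations $\ell_1\oplus\ell_2\oplus\ell_3=b$, all with the same $b$. Let $n_\ell$ be the number of occurrences of $\ell$. The system is \emph{balanced} if $n_\ell=n_{\bar\ell}$ for all $\ell$. We write $\langle\cdot\rangle$ for the average over the equations. For a function $F$ on literals, $\avg(F)$ is its average over all $3m$ occurrences, and $F$ is \emph{odd} if $F(\bar\ell)=-F(\ell)$.

We always discard unused variables and repeat every equation $N$ times, where $N$ is a large even constant. Thus each $n_\ell$ is even and at least $N$. The notation $o(\cdot)$ refers to $N\to\infty$, uniformly in the system.

\section{Random Wirings}\label{sec:wiring}

Fix a balanced system and $d\in\{1,2\}$. Every equation has a \emph{gadget}, which contains $d$ \emph{elements} for each of its three literals. An element of the literal $\ell$ has four \emph{legs}. Legs $1$ and $2$ are labelled $\ell$, and legs $3$ and $4$ are labelled $\bar\ell$. Leg $1$ is the \emph{contact}, and the other three legs are \emph{stubs}.

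A \emph{wiring} is a perfect matching of the stubs in which matched stubs have the same label. Its pairs are called \emph{wires}. We choose it independently for each label $\ell$, in one of two ways. Write $n=n_\ell$.
\begin{itemize}
\item \emph{Undirected wiring} ($d=1$). The label $\ell$ has $n$ stubs numbered $2$, and $2n$ stubs numbered $3$ or $4$. We choose uniformly among the matchings in which no wire joins two stubs numbered $2$.
\item \emph{Directed wiring} ($d=2$). Of the $6n$ stubs labelled $\ell$, half are designated as incoming and half as outgoing. We choose a uniform bijection between the two halves.
\end{itemize}

\begin{lemma}\label{lem:wiring}
The following hold for both wirings.
\begin{enumerate}
\item[(a)] Fix a bit on every stub. Let $p_\ell(0)^2$ and $p_\ell(1)^2$ be the frequencies of $0$ and $1$ among the stubs labelled $\ell$, with $p_\ell\geq 0$. The probability that every wire joins equal bits is at most
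\[
e^{o(m)}\prod_{\text{stubs}}p_{\text{label}}(\text{bit}).
\]
\item[(b)] In the multigraph whose vertices are the gadgets and whose edges are the wires, the expected maximum number of edge-disjoint cycles is $o(m)$. Loops and pairs of parallel edges count as cycles.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider one label. Let $f$ be the frequency of $1$ among its stubs, and let $H$ be the binary entropy in natural units. The stubs of this label contribute $e^{-3dnH(f)/2}$ to the product. It suffices to prove this bound up to a factor $n^{O(1)}$, because $\sum_\ell\ln n_\ell=o(m)$.

In the directed case, the probability is zero unless both halves have frequency $f$. It then equals $\binom{3n}{3nf}^{-1}\leq n^{O(1)}e^{-3nH(f)}$.

In the undirected case, let $f_1$ be the frequency of $1$ among the stubs numbered $2$, and $f_2$ the frequency among the others. A wiring consists of an injection of the first group into the second and a matching of the $n$ stubs left over. If all wires join equal bits, the stubs left over have frequency $f_3=2f_2-f_1$. Counting injections and matchings for each bit and applying Stirling's formula bounds the probability by
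\[
n^{O(1)}\exp\big(-2nH(f_2)+\tfrac n2H(f_3)\big).
\]
Since $f=(f_1+2f_2)/3$, we have $f_2=\frac34f+\frac14f_3$. By concavity of $H$, the exponent is at most $-\frac32nH(f)$.

(b) Fix $K$ and let $N>2K$. Conditioned on fewer than $K$ given wires, any further pair of stubs labelled $\ell$ is a wire with probability at most $1/n_\ell$, by symmetry. A label has at most $6n_\ell$ stubs and a gadget has at most $18$. Follow a cycle of length at most $K$ from one of its stubs. Each wire except the last contributes a factor of at most $6\cdot18$ to the expected number of such cycles, and the last contributes at most $18/N$. So this expectation is $O_K(m/N)$. There are at most $9m$ wires, so at most $9m/K$ edge-disjoint cycles are longer. Now let $N$, and then $K$, tend to infinity.
\end{proof}

\section{The Pattern Problem}\label{sec:pattern}

We first construct the systems from which we reduce. We then define an intermediate problem on their wired gadgets and bound its optimum.

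\subsection{The Equations}

Property (a) below is the usual soundness of H\aa stad's test. The layers are needed for property~(b).

\begin{theorem}\label{thm:pcp}
For every $\eps>0$ and $b\in\{0,1\}$, it is $\NP$-hard to distinguish the following two cases for a balanced system.

\noindent\textsc{Yes}: Some assignment violates at most $\eps m$ equations.

\noindent\textsc{No}: Both of the following hold.
\begin{enumerate}
\item[(a)] $|\langle F_1(\ell_1)F_2(\ell_2)F_3(\ell_3)\rangle|\leq\eps$ for all functions $F_1,F_2,F_3$ from the literals to $[-1,1]$ of which at least one is odd.
\item[(b)] $\langle F(\ell_1)F(\ell_2)F(\ell_3)\rangle\geq\avg(F)^3-\eps$ for every function $F$ from the literals to $[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $\eps<1/2$ is rational. We start from Label Cover. An instance is a bipartite graph in which every edge $(w,u)$ carries a map from the labels of $w$ to the labels of $u$. A labelling satisfies the edge if this map sends the label of $w$ to the label of $u$. For every $\delta>0$ there are label sets of constant size for which it is $\NP$-hard to decide whether all edges, or at most a $\delta$ fraction of them, can be satisfied~\cite{ALM98,R98}.

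Choose $L$ edges $(w_1,u_1),\dots,(w_L,u_L)$ independently, and put
\[
v_i=(u_1,\dots,u_i,w_{i+1},\dots,w_L)\qquad(1\le i\le L).
\]
A label of such a tuple is a tuple of labels. Choose a uniform pair $i<j$. The edge maps induce a map $\pi$ from the labels of $v_i$ to those of $v_j$. If the instance is satisfiable, one labelling of the tuples satisfies all these constraints. In the other case, any labelling satisfies $\pi$ with probability at most $\delta$. Indeed, fixing $i$, $j$ and all edges except the $j$-th turns it into a labelling of the original instance.

The literals are the pairs $(v,f)$, where $f$ is a $\{0,1\}$-valued function on the labels of the tuple $v$. The negation of $(v,f)$ is $(v,f\oplus1)$. Choose uniform functions $f$ for $v_j$ and $g$ for $v_i$. Choose also a function $\nu$ for $v_i$ whose values are independently $1$ with probability $\eps$. The equation has the literals
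\[
\ell_1=(v_j,f),\qquad \ell_2=(v_i,g),\qquad \ell_3=\big(v_i,\;g\oplus(f\circ\pi)\oplus\nu\oplus b\big).
\]
Listing all outcomes with their multiplicities gives a system of polynomial size. It is balanced, because each of the three functions is uniform. Given a satisfying labelling, assign to $(v,f)$ the value of $f$ at the label of $v$. This violates an $\eps$ fraction of the equations.

Now consider the other case. Expand each $F_r(v,\cdot)$ in the characters of the sets of labels of $v$. For a set $\beta$ of labels of $v_i$, let $\pi_2\beta$ be the set of labels with an odd number of preimages in $\beta$. Then $\langle F_1(\ell_1)F_2(\ell_2)F_3(\ell_3)\rangle$ is the expectation of
\begin{equation}\label{eq:fourier}
\sum_\beta \widehat F_{1,v_j}(\pi_2\beta)\,\widehat F_{2,v_i}(\beta)\,\widehat F_{3,v_i}(\beta)\,(1-2\eps)^{|\beta|}(-1)^{b|\beta|}.
\end{equation}
Label $v_j$ by a random member of a set $\alpha$ drawn with probability $\widehat F_{1,v_j}(\alpha)^2$, and label $v_i$ in the same way using $F_2$. Use an arbitrary label if the set is empty or no set is drawn. This labelling shows that
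\[
\mathbb E\sum_{\pi_2\beta\ne\emptyset}\widehat F_{1,v_j}(\pi_2\beta)^2\,\widehat F_{2,v_i}(\beta)^2/|\beta|\leq\delta.
\]
We have $(1-2\eps)^{2|\beta|}\leq1/(4\eps|\beta|)$. By Cauchy--Schwarz and Parseval, the terms of \eqref{eq:fourier} with $\pi_2\beta\neq\emptyset$ therefore contribute at most $\sqrt{\delta/4\eps}$ in absolute value. We choose $\delta$ so that this is at most $\eps/2$.

In the remaining terms, $\pi_2\beta$ is empty and $|\beta|$ is even. An odd function has nonzero coefficients only on sets of odd size. This proves (a).

For (b), all remaining terms are nonnegative. The term $\beta=\emptyset$ is $a_ja_i^2$, where $a_i\in[0,1]$ is the mean of $F(v_i,\cdot)$. Fix the $L$ edges. For the moment, let $i\leq j$ be two independent uniform indices put in order. Write $X=\mathbb E a_i$ and $Y=\mathbb E a_j$, so that $\mathbb E a_ia_j=((X+Y)/2)^2$. By Cauchy--Schwarz and then the AM--GM inequality,
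\[
Y\cdot\mathbb E a_ja_i^2\;\geq\;\Big(\frac{X+Y}2\Big)^4\;\geq\;Y\Big(\frac{2X+Y}3\Big)^3.
\]
Hence $\mathbb E a_ja_i^2\geq((2X+Y)/3)^3$; if $Y=0$, then all $a_i$ vanish and this is trivial. Returning to pairs $i<j$ changes the distribution by $1/L$ and this inequality by at most $4/L$. The average of $(2X+Y)/3$ over the edges is then $\avg(F)$. Convexity of the cube gives (b) for $L\geq8/\eps$.
\end{proof}

\subsection{Patterns}

Fix a penalty $\pen(\beta)\geq0$ for every $\beta\in\{0,1\}^4$ with an even number of ones, where $\pen(1100)=\pen(0011)=0$. Fix also $\phi\in(0,\infty]$ and $\Lambda>0$. Split the contacts of each gadget into $d$ triples, each with one contact for each literal of the equation.

A \emph{pattern} declares every gadget \emph{ordinary} or \emph{exceptional}. It puts a bit on every stub and on every contact of an ordinary gadget, subject to three conditions:
\begin{itemize}
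\item every wire joins equal bits;
\item every element of an ordinary gadget has an even number of ones;
\item in an ordinary gadget, the $d$ triples of contacts have the same parity.
\end{itemize}
An exceptional gadget has penalty $\Lambda$. The penalty of an ordinary gadget is the sum of $\pen$ over its elements, plus $\phi$ if the parity of its triples differs from $b$. The penalty of the pattern is the sum over all gadgets.

To bound this penalty, choose $\rho\in(0,1)$ and numbers
\begin{gather*}
\omega\geq\max\big(\rho^{\pen(0000)},\rho^{\pen(1111)}\big),\\
\omega_0\geq\rho^{\pen(0110)}+\rho^{\pen(0101)},\qquad
\omega_1\geq\rho^{\pen(1010)}+\rho^{\pen(1001)}.
\end{gather*}
For nonnegative unit vectors $p=(p_0,p_1)$ and $\bar p=(\bar p_0,\bar p_1)$, put
\begin{equation}\label{eq:T}
T_0=p_0(\bar p_1^2+\omega\bar p_0^2)+\omega_0p_1\bar p_0\bar p_1,\qquad
T_1=p_1(\bar p_0^2+\omega\bar p_1^2)+\omega_1p_0\bar p_0\bar p_1.
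\end{equation}
Thus $T_0$ and $T_1$ are weighted counts of the ways to fill an element whose contact has bit $0$ and $1$, respectively. Let $\bar T_0,\bar T_1$ be the same expressions with $p$ and $\bar p$ exchanged, and define
\[
S=T_0\bar T_0+T_1\bar T_1,\qquad R=T_0\bar T_0-T_1\bar T_1,\qquad V=T_0\bar T_1+T_1\bar T_0.
\]
If $d=1$, we take $\phi=\infty$ and set $D=\lambda=1$ and $\theta=0$. If $d=2$, we choose $D>0$, $\lambda\geq1$ and $\theta\geq0$ such that
\begin{equation}\label{eq:check}
t^2+\rho^\phi(1-t)^2\leq D^2(t+\theta)^{2\lambda}\qquad\text{for all }t\in[0,1].
\end{equation}

\begin{theorem}\label{thm:pattern}
Let $C\geq0.731$ and $0\le\kappa<(1+4\theta)^{-1/3}$. Suppose that for all $p,\bar p$ there are $P>0$ and $q\in[0,1]$ with
\begin{equation}\label{eq:cond}
S+\tfrac52|R|^3\leq P\,\frac{1-q}2,\qquad V\leq P\,\frac{1+q}2,\qquad P(1-\kappa q)^\lambda\leq C.
\end{equation}
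Put
\[
G=3\ln C+\ln D+\lambda\ln(\tfrac14+\theta)-2\lambda\ln\big(1-\kappa^{3/2}\sqrt{1+4\theta}\big),
\]
and let $\gamma<dG/(2\ln\rho)$. Then there is a $\Lambda$ such that the following holds for all sufficiently small $\eps$ and all sufficiently large $N$. If the system is a \textsc{No} instance of Theorem~\ref{thm:pcp}, then with probability at least $0.9$ over the wiring, every pattern has penalty at least $\gamma m$.
\end{theorem}

\begin{proof}
Fix $\delta>0$ with $dG/2+4\delta<\gamma\ln\rho$. The expression $G$ is continuous in $\theta$. So we can fix $\theta'>\theta$ with $\kappa^3(1+4\theta')<1$ such that the corresponding value $G'$ is at most $G+\delta$.

\medskip\noindent\textbf{Counting.}
Let $Z$ be the sum of $\rho^{\text{penalty}}$ over all patterns. Given a nonnegative unit vector $p_\ell$ for every literal, let $T^\ell_0,T^\ell_1$ be the values \eqref{eq:T} for $p=p_\ell$ and $\bar p=p_{\bar\ell}$. For an equation, put
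\[
A=\prod_{i=1}^3\big(T_0^{\ell_i}+T_1^{\ell_i}\big),\qquad
Y=\sum_{\beta_1\oplus\beta_2\oplus\beta_3=b}\;\prod_{i=1}^3T^{\ell_i}_{\beta_i},\qquad
W=Y^d+\rho^\phi(A-Y)^d.
\]
Weight each way of filling a gadget by $\rho^{\text{penalty}}$ times the product of $p_{\text{label}}(\text{bit})$ over its stubs. The total weight is at most $W$ for an ordinary gadget, and at most $\zeta=2^{18}\rho^\Lambda$ for an exceptional one. The frequencies of the bits on the labels have $e^{o(m)}$ possible values. Lemma~\ref{lem:wiring}(a) therefore gives
\begin{equation}\label{eq:Z}
\ln\mathbb EZ\leq o(m)+m\max_{(p_\ell)}\big\langle\ln(W+\zeta)\big\rangle.
\end{equation}
Fix the vectors $p_\ell$ from now on. The numbers $S,R,V$ depend only on the variable, not on the sign of the literal. Choose $P$ and $q$ for each variable as in \eqref{eq:cond}, and increase $P$ until $P=C(1-\kappa q)^{-\lambda}$. In particular, $P\geq C$. Below, a subscript $i$ refers to the variable of $\ell_i$.

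\medskip\noindent\textbf{Pairing opposite signs.}
For $\sigma\in\{\pm1\}^3$, let $A_\sigma,Y_\sigma,W_\sigma$ be the values obtained after negating the literals $\ell_i$ with $\sigma_i=-1$. Put $\Pi=P_1P_2P_3$ and $t_\sigma=Y_\sigma Y_{-\sigma}/\Pi$. Since $A_\sigma A_{-\sigma}=\prod_i(S_i+V_i)\leq\Pi$, we have $t_\sigma\in[0,1]$.

For $d=1$, we have $W_\sigma W_{-\sigma}=\Pi t_\sigma$. For $d=2$, multiplying out gives
\[
W_\sigma W_{-\sigma}\leq(Y_\sigma Y_{-\sigma})^2+\rho^\phi(A_\sigma A_{-\sigma}-Y_\sigma Y_{-\sigma})^2\leq\Pi^2\big(t_\sigma^2+\rho^\phi(1-t_\sigma)^2\big).
\]
In both cases, $W_\sigma W_{-\sigma}\leq(D\Pi(t_\sigma+\theta)^\lambda)^d$. Now $W$ is bounded, $\Pi\geq C^3$ and $\theta'>\theta$. Hence we can fix $\Lambda$ so large that
\begin{equation}\label{eq:pair}
(W_\sigma+\zeta)(W_{-\sigma}+\zeta)\leq\big(D\,\Pi\,(t_\sigma+\theta')^\lambda\big)^d .
\end{equation}

Next we average $t_\sigma$ over the eight sign vectors. Multiplying out the formula
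$Y=\frac12\big(\prod_i(T^{\ell_i}_0+T^{\ell_i}_1)+(-1)^b\prod_i(T^{\ell_i}_0-T^{\ell_i}_1)\big)$ gives
\[
\mathbb E_\sigma Y_\sigma Y_{-\sigma}=\Gamma(S,V)+\tfrac{(-1)^b}2R_1R_2R_3,
\]
where
\[
\Gamma(S,V)=\tfrac14\prod_i(S_i+V_i)+\tfrac14\prod_i(S_i-V_i)=\tfrac12\big(S_1S_2S_3+S_1V_2V_3+V_1S_2V_3+V_1V_2S_3\big).
\]
Let $\tilde S_i=P_i(1-q_i)/2$ and $\tilde V_i=P_i(1+q_i)/2\geq C/2$. By \eqref{eq:cond} and the AM--GM inequality,
\[
\Gamma(\tilde S,\tilde V)-\Gamma(S,V)\geq\frac12\cdot\frac{C^2}4\cdot\frac52\sum_i|R_i|^3\geq\frac{15C^2}{16}|R_1R_2R_3|\geq\frac12|R_1R_2R_3|.
\]
Since $\Gamma(\tilde S,\tilde V)=\Pi(1-q_1q_2q_3)/4$, it follows that $\mathbb E_\sigma t_\sigma\leq(1-q_1q_2q_3)/4$. Together with \eqref{eq:pair} and the concavity of the logarithm, this yields
\begin{equation}\label{eq:local}
\mathbb E_\sigma\ln(W_\sigma+\zeta)\leq\frac d2\Big(\ln\Pi+\ln D+\lambda\ln(\tfrac14+\theta')+\lambda\ln\Big(1-\frac{q_1q_2q_3}{1+4\theta'}\Big)\Big).
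\end{equation}

\medskip\noindent\textbf{Averaging over the equations.}
The quantity $\ln(W+\zeta)$ is a fixed continuous function of the six unit vectors $p_{\ell_i},p_{\bar\ell_i}$. Approximate it uniformly within $\delta/4$ by a polynomial in their coordinates. Each monomial has the form $F_1(\ell_1)F_2(\ell_2)F_3(\ell_3)$ with values $F_i\in[0,1]$. Split each $F_i$ into its even and odd parts. The product of the three even parts is the mean of the monomial over $\sigma$. By Theorem~\ref{thm:pcp}(a), each of the seven other products has average at most $\eps$ in absolute value. The polynomial does not depend on $\eps$, so for small $\eps$,
\begin{equation}\label{eq:signs}
\big\langle\ln(W+\zeta)\big\rangle\leq\big\langle\mathbb E_\sigma\ln(W_\sigma+\zeta)\big\rangle+\delta .
\end{equation}

It remains to average \eqref{eq:local}. Let $M_r=\avg(q^r)$. Expanding the logarithms gives
\[
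\Big\langle\ln\Pi+\lambda\ln\Big(1-\frac{q_1q_2q_3}{1+4\theta'}\Big)\Big\rangle
=3\ln C+\lambda\sum_{r\geq1}\frac1r\Big(3\kappa^rM_r-\frac{\langle(q_1q_2q_3)^r\rangle}{(1+4\theta')^r}\Big).
\]
By Theorem~\ref{thm:pcp}(b), $\langle(q_1q_2q_3)^r\rangle\geq M_r^3-\eps$. For $x,y>0$ and $M\geq0$ we have $3xM-yM^3\leq2x^{3/2}y^{-1/2}$. So the sum over $r$ is at most
\[
\sum_{r\geq1}\frac2r\big(\kappa^{3/2}\sqrt{1+4\theta'}\big)^r+\eps\sum_{r\geq1}\frac{(1+4\theta')^{-r}}r
=-2\ln\big(1-\kappa^{3/2}\sqrt{1+4\theta'}\big)+O(\eps).
\]
Hence the average of \eqref{eq:local} is at most $dG'/2+O(\eps)$. With \eqref{eq:Z} and \eqref{eq:signs}, we obtain $\ln\mathbb EZ\leq(dG/2+3\delta)m$ for small $\eps$ and large $N$.

A pattern of penalty less than $\gamma m$ would give $Z>\rho^{\gamma m}$. By Markov's inequality this has probability at most $e^{-\delta m}$, which is below $0.1$ for large $N$.
\end{proof}

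We will check \eqref{eq:cond} in the following coordinates.

\begin{lemma}\label{lem:coord}
Put $x=p_0\bar p_0$, $y=p_1\bar p_1$, $z=x+y$ and $h=x-y$. Put also $\xi_0=\omega x+\omega_0y$ and $\xi_1=\omega_1x+\omega y$. Then $|h|\leq z\leq1$, and
\begin{gather*}
T_0\bar T_0=x(y-\xi_0)^2+\xi_0(1-h^2),\qquad T_1\bar T_1=y(x-\xi_1)^2+\xi_1(1-h^2),\\
V=B\sqrt{1-h^2},\qquad\text{where }B=1-h^2-3xy+x\xi_0+y\xi_1+\xi_0\xi_1 .
\end{gather*}
\end{lemma}

\begin{proof}
Cauchy--Schwarz gives $z\leq1$. We have $T_0=p_0\bar p_1^2+\bar p_0\xi_0$ and $T_1=p_1\bar p_0^2+\bar p_1\xi_1$. The numbers $p_0\bar p_1$ and $p_1\bar p_0$ have product $xy$ and sum $\sqrt{1-h^2}$. The formulas follow by multiplying out.
\end{proof}

\section{TSP}\label{sec:tsp}

\begin{theorem}\label{thm:tsp}
Unless $\NP=\RP$, no polynomial-time algorithm, deterministic or randomized, approximates the metric TSP within a factor of $32/31$.
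\end{theorem}

Each element will be a rectangle that a tour should enter and leave either through legs $1,2$ or through legs $3,4$. It is the inequality gadget of~\cite{KLS15} with both of its vertices split. The equations are enforced by the condition that degrees are even.

\subsection{Construction}

Take a system with $b=0$ and an undirected wiring.
\begin{itemize}
\item An element has four cities $c_1,\dots,c_4$, and leg $i$ is attached at $c_i$. The \emph{long sides} $c_1c_3$ and $c_2c_4$ are forced edges of length $7$. The \emph{short sides} $c_1c_2$ and $c_3c_4$ are unforced edges of length $2$.
\item Legs $1,2,3,4$ have lengths $6,2,4,4$. A wire is an edge whose length is the sum of the lengths of its two stubs. No wire joins two stubs numbered $2$, so every wire has length $6$ or $8$.
\item Every gadget has a \emph{hub}, which is not a city. Its three contacts are edges of length $6$ to the hub.
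\item A further city $o$ is joined to every hub and every city $c_i$ by an edge of length $72+\Lambda$.
\end{itemize}

\subsection{Tour from Assignment}

\begin{lemma}\label{lem:tspyes}
If some assignment violates at most $\eps m$ equations, then with probability at least $0.9$ there is a tour of length at most $72m+O_\Lambda(\eps+o(1))m$.
\end{lemma}

\begin{proof}
Use every contact and every wire whose label is true. In an element of a true literal, add the path $c_1c_3c_4c_2$. In an element of a false literal, add the path $c_3c_1c_2c_4$. Each element costs $16$ for its path and $8$ for its legs, so each gadget costs $72$. Only the hubs of violated equations have odd degree. Join each of them to $o$, which makes all degrees even.

Every component that avoids $o$ contains an element, and hence a wire. An even number of its wires leaves each gadget, so its wires contain a cycle of the multigraph in Lemma~\ref{lem:wiring}(b). With probability at least $0.9$ there are thus only $o(m)$ components. Join each of them to $o$ by a doubled edge.
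\end{proof}

\subsection{Pattern from Tour}

We use $\phi=\infty$ and the penalties in the last row of the following table. The other rows are explained in the proof below.
\[
\begin{array}{l|cccccccc}
\text{bits}&1100&0011&0000&1111&0110&0101&1001&1010\\\hline
\text{legs}&8&8&0&16&6&6&10&10\\
\text{sides and parent edges}&16&16&30&14&23&25&23&25\\\hline
\pen&0&0&6&6&5&7&9&11
\end{array}
\]

\begin{lemma}\label{lem:tspno}
A tour of length $72m+\Delta$ yields a pattern of penalty at most $\Delta$.
\end{lemma}

\begin{proof}
Let $J$ be the set of edges that the tour uses an odd number of times. Declare a gadget exceptional if the tour uses one of its edges to $o$. Give a leg the bit $1$ if its edge is in $J$. All degrees in $J$ are even, so this is a pattern, and the contacts of each ordinary gadget have even parity.

Consider the components formed by $J$ and the forced edges on the vertices that the tour visits. The tour connects them by edges that it uses at least twice. Among these edges choose a spanning tree on the components, rooted at the component of $o$. Every other component then has a \emph{parent edge}.

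We now distribute the length of the tour. An exceptional gadget receives the length $72+\Lambda$ of one of its edges to $o$. An element of an ordinary gadget receives:
\begin{itemize}
\item the lengths of its legs with bit $1$;
\item $2$ for each short side in $J$;
\item $7$ for each long side in $J$, and $14$ for each long side not in $J$;
\item twice the length of the parent edge of each component contained in the element.
\end{itemize}
No part of the tour is counted twice.

The four bits determine which sides are in $J$, up to taking the complement in the rectangle. For $1100$ and $0011$, the two choices cost $16$ and $30$. For $1111$, they cost $14$ and $32$. For $0110$ and $1001$, both cost $23$.

For $1010$, one choice costs $25$. The other has only $c_1c_3$ in $J$ and costs $21$. It leaves $c_2c_4$ as a component, whose parent edge adds at least $4$. The case $0101$ is symmetric.

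For $0000$, the sides cost at least $18$ and the element is a union of components. Among them, one nearest to the root has a parent edge that leaves the element. This edge has length at least $6$, so it adds at least $12$.

Thus every element of an ordinary gadget receives at least $24$ plus its penalty.
\end{proof}

Take $\rho=2/3$. Since $\rho^6<0.088$, $\rho^5+\rho^7<0.191$ and $\rho^9+\rho^{11}<0.038$, we may use $(\omega,\omega_0,\omega_1)=(0.088,0.191,0.038)$.

\begin{lemma}\label{lem:tspnum}
For these values, condition \eqref{eq:cond} holds with $C=0.732$, $\kappa=1/3$ and $\lambda=1$.
\end{lemma}

\begin{proof}
Substitute $x=(z+h)/2$ and $y=(z-h)/2$ in Lemma~\ref{lem:coord}. With coefficients rounded to six decimals, this gives
\begin{align*}
S&=0.2025z+0.160465z^3-0.355221zh^2-h(0.0765-0.037236z^2-0.039264h^2),\\
R&=0.0765z-0.030504z^3-0.045996zh^2-h(0.0265+0.230645z^2-0.264889h^2),\\
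B&=1-0.639962z^2-0.006732zh-0.261963h^2.
\end{align*}
The estimates below hold for the exact coefficients. Write $\eta=|h|\leq z$.

The first three terms of $R$ have a sum in $[0,0.047]$, so $|R|\leq0.047+0.26\eta$. Using $\eta^2\leq\eta/4+\eta^3$ and $\eta^3\leq z\eta^2$, we get
\[
\tfrac52|R|^3\leq0.0003+0.0103\eta+0.068z\eta^2 .
\]
The bracket in $S$ lies between $0$ and $0.0765-0.0372z^2$. Hence $\tilde S=S+\frac52|R|^3$ satisfies
\begin{equation}\label{eq:Splus}
\tilde S\leq0.0003+0.2025z+0.1605z^3+(0.0868-0.0372z^2)\eta-0.287z\eta^2 .
\end{equation}
The right side increases with $z$ on $[\eta,1]$, so
\[
\tilde S\leq0.3633+0.0496\eta-0.287\eta^2<0.366.
\]

Next, $B\geq1-0.91z^2\geq1-z$ and $\sqrt{1-\eta^2}\leq1-\eta^2/2$. Therefore
\[
V\leq1-0.6399z^2+0.0068\eta-(0.7619-0.5z)\eta^2 .
\]
Adding twice \eqref{eq:Splus} gives
\[
2\tilde S+V\leq(1.0006+0.405z-0.6399z^2+0.321z^3)+(0.1804\eta-0.7619\eta^2).
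\]
The first bracket equals $1.0867-(1-z)(0.0861-0.3189z+0.321z^2)$, and this quadratic has negative discriminant. The second bracket is at most $0.0107$. So $2\tilde S+V<1.098$.

Put $\tilde V=1.098-2\tilde S$. Then $\tilde V\geq V$ and $\tilde V\geq0.366\geq\tilde S$. Take $P=\tilde S+\tilde V$ and $q=(\tilde V-\tilde S)/P$. The first two inequalities of \eqref{eq:cond} hold, and $P(1-q/3)=\frac23(2\tilde S+\tilde V)=0.732$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
With the constants of Lemma~\ref{lem:tspnum},
\[
G=3\ln0.732-\ln4-2\ln(1-3^{-3/2})<-1.8947,\qquad \frac G{2\ln(2/3)}>2.336 .
\]
Apply Theorem~\ref{thm:pattern} with $\gamma=2.335$ to fix $\Lambda$. Then choose $\eps$ small and $N$ and $k$ large.

For a \textsc{Yes} instance, Lemma~\ref{lem:tspyes} gives a tour of length at most $72.001m$ with probability at least $0.9$. For a \textsc{No} instance, Theorem~\ref{thm:pattern} and Lemma~\ref{lem:tspno} show that, with probability at least $0.9$, every tour has length at least $74.33m$. Since $74.33/72.001>32/31$, an algorithm with ratio $32/31$ would distinguish the two cases. This gives $\NP\subseteq\mathbf{BPP}$, which implies $\NP=\RP$.
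\end{proof}

\section{ATSP}\label{sec:atsp}

\begin{theorem}\label{thm:atsp}
Unless $\NP=\RP$, no polynomial-time algorithm, deterministic or randomized, approximates the ATSP within a factor of $19/18$.
\end{theorem}

An element will be a single forced edge, whose direction of traversal encodes the value of a literal, as in~\cite{KLS15}. An equation will also be a single forced edge. Two of its literals pass through this edge in one direction and the third passes in the other. For bits $x_1,x_2,x_3$, the net flow $x_1+x_2-x_3$ is $\pm1$ exactly when $x_1\oplus x_2\oplus x_3=1$.

\subsection{Construction}

Take a system with $b=1$ and let $d=2$. Each literal of an equation has one \emph{forward} element and one \emph{backward} element.
\begin{itemize}
\item An element has two cities $c,c'$, joined by a forced edge of length $1$. In a forward element, leg $1$ enters $c$, leg $2$ leaves $c'$, leg $3$ enters $c'$ and leg $4$ leaves $c$. In a backward element, all four directions are reversed.
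\item Every leg has length $1/2$. Each label $\ell$ has $3n_\ell$ incoming and $3n_\ell$ outgoing stubs, so we can use a directed wiring. A wire is an arc of length $1$.
\item Every gadget has two cities $a,a'$, joined by a forced \emph{check edge} of length $12/5$. The contacts are arcs of length $1/2$. For $\ell_1$ and $\ell_2$, the contact of the backward element enters $a$, and the contact of the forward element leaves $a'$. For $\ell_3$, the contact of the backward element enters $a'$, and the contact of the forward element leaves $a$.
\item A further city $o$ is joined in both directions to all cities $c,c',a,a'$ by arcs of length $14.4+\Lambda$.
\end{itemize}
The two triples of a gadget are the contacts at $a$ and the contacts at $a'$.

\subsection{Tour from Assignment}

\begin{lemma}\label{lem:atspyes}
If some assignment violates at most $\eps m$ equations, then with probability at least $0.9$ there is a tour of length at most $14.4m+O_\Lambda(\eps+o(1))m$.
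\end{lemma}

\begin{proof}
Use every contact and every wire whose label is true. Each element is then entered at one city and left at the other, so we traverse its forced edge once. It costs $2$, including its legs.

If the literals of an equation have values $x_1,x_2,x_3$, we must send the net flow $x_1+x_2-x_3$ from $a$ to $a'$. For a satisfied equation this flow is $\pm1$, and we traverse the check edge once. The gadget then costs $6\cdot2+2.4=14.4$. For a violated equation the flow is $0$ or $2$, and we traverse the check edge twice.

All vertices now have equal indegree and outdegree. At most $\eps m$ components consist of a check edge alone. As in Lemma~\ref{lem:tspyes}, the wires of every other component that avoids $o$ contain a cycle. So with probability at least $0.9$ there are $o(m)$ such components. Join each component to $o$ by two opposite arcs.
\end{proof}

\subsection{Pattern from Tour}

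We use $\phi=12/5$ and $\pen(0000)=\pen(1111)=2$. The strings $0110$, $0101$, $1001$ and $1010$ have penalty $1$.

\begin{lemma}\label{lem:atspno}
A tour of length $14.4m+\Delta$ yields a pattern of penalty at most $\Delta$.
\end{lemma}

\begin{proof}
Declare a gadget exceptional if the tour uses an arc between it and $o$, and charge that arc to the gadget. Give each leg the parity of the number of times its arc is used.

Consider an element of an ordinary gadget whose legs are used $f_1,\dots,f_4$ times. Flow conservation gives $f_1+f_3=f_2+f_4$, so the number of ones is even. The legs cost $f_1+f_3$ in total, and this is at least $1$ because the tour is connected. The forced edge has net flow $\pm(f_1-f_4)$. So the element costs at least $2$, plus $1$ if $f_1+f_3$ is even, plus $1$ if $f_1-f_4$ is even. This is exactly $2$ plus its penalty.

In an ordinary gadget, the net flow on the check edge has the parity of the triple at $a$, and also that of the triple at $a'$. The two parities therefore agree. The check edge costs at least $12/5$, and at least $12/5+\phi$ if this parity is even.
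\end{proof}

Take $\rho=1/10$ and $(\omega,\omega_0,\omega_1)=(0.01,0.2,0.2)$.

\begin{lemma}\label{lem:atspnum}
For these values, \eqref{eq:check} holds with $D^2=1.05$, $\lambda=2$ and $\theta=1/4$. Moreover, \eqref{eq:cond} holds with $C=0.7322$ and $\kappa=0.178$.
\end{lemma}

\begin{proof}
We have $\rho^\phi=10^{-2.4}<0.004$. The polynomial
\[
1.05(t+\tfrac14)^4-t^2-0.004(1-t)^2-1.05\,t(t-0.22)^2(t+1.44)
\]
equals $0.00421t^2+0.0004442t+0.0001015625$, which is positive for $t\geq0$. This proves \eqref{eq:check}.

Lemma~\ref{lem:coord} gives the exact formulas
\begin{align*}
S&=0.21z+0.156025z^3-0.365925zh^2,\\
R&=-h(0.19+0.163925z^2-0.354025h^2),\\
B&=1-0.633975z^2-0.354025h^2 .
\end{align*}
Hence $|R|\leq0.354|h|$ and $\frac52|R|^3\leq0.12zh^2$. It follows that
\[
S+\tfrac52|R|^3\leq\tilde S:=0.21z+0.1561z^3,\qquad V\leq\tilde V:=1-0.6339z^2 .
\]
We have $\tilde S\leq0.3661\leq\tilde V$. Take $P=\tilde S+\tilde V$ and $q=(\tilde V-\tilde S)/P$, so that the first two inequalities of \eqref{eq:cond} hold. For the third, note that
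\[
P(1-0.327q)=1.327\tilde S+0.673\tilde V=0.7322-(1-z)(0.0592-0.21947z+0.2071447z^2).
\]
This quadratic has negative discriminant, so $P(1-0.327q)\leq0.7322$.

If $q\leq0.9$, then $(1-0.178q)^2\leq1-0.327q$, and we are done. If $q>0.9$, we use $P\leq1+0.21z-0.4778z^2<1.03$ and obtain $P(1-0.178q)^2<1.03\cdot0.8398^2<0.7322$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:atsp}]
With the constants of Lemma~\ref{lem:atspnum},
\[
G=3\ln0.7322+\tfrac12\ln1.05-2\ln2-4\ln\big(1-\sqrt2\cdot0.178^{3/2}\big)<-1.8478 .
\]
Since $d=2$ and $1.8478/\ln10>0.8024$, we may apply Theorem~\ref{thm:pattern} with $\gamma=0.802$ to fix $\Lambda$. Then choose $\eps$ small and $N$ and $k$ large.

By Lemma~\ref{lem:atspyes}, a \textsc{Yes} instance has a tour of length at most $14.4001m$. By Theorem~\ref{thm:pattern} and Lemma~\ref{lem:atspno}, every tour of a \textsc{No} instance has length at least $15.201m$. Each statement holds with probability at least $0.9$. Since $15.201/14.4001>19/18$, the theorem follows as in the symmetric case.
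\end{proof}

\section{Concluding Remarks}

We have proved the inapproximability bounds $32/31$ for TSP and $19/18$ for ATSP under the assumption $\NP\neq\RP$. They remain far below $4/3$ and $2$, the known lower bounds on the integrality gaps of the standard linear programs (see~\cite{CGK06} for the latter). We do not know how to approach those values. There may be room for smaller gains within the present construction, since our analysis of ATSP records only the parities of the flows.

We also do not know how to remove the randomness. An amplifier for a variable of bounded degree can be found by exhaustive search. The conclusion of Theorem~\ref{thm:pattern}, in contrast, concerns the wirings of all variables jointly. A deterministic construction of such wirings would give both bounds under the assumption $\mathbf P\neq\NP$.

\begin{thebibliography}{99}

\bibitem{ALM98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM} 45, 1998.

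\bibitem{BK01} P.~Berman and M.~Karpinski. Efficient amplifiers and bounded degree optimization. ECCC TR01-053, 2001.

\bibitem{B88} B.~Bollob\'as. The isoperimetric number of random regular graphs. \emph{European J. Combin.} 9, 1988.

\bibitem{BGH26} R.-D.~Buhai, S.~Ghoshal, N.~Huang, P.~Kothari, E.~Lee, K.~Makarychev and Y.~Makarychev. Optimal algorithms and hardness for Max-Cut in bounded degree graphs. arXiv:2610.27216, 2026.

\bibitem{CGK06} M.~Charikar, M.~X.~Goemans and H.~Karloff. On the integrality ratio for the asymmetric traveling salesman problem. \emph{Math. Oper. Res.} 31, 2006.

\bibitem{CC22} M.~Chleb\'ik and J.~Chleb\'ikov\'a. Weighted amplifiers and inapproximability results for Travelling Salesman problem. \emph{J. Comb. Optim.} 43, 2022.

\bibitem{C76} N.~Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical report, Carnegie Mellon University, 1976.

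\bibitem{DGKR05} I.~Dinur, V.~Guruswami, S.~Khot and O.~Regev. A new multilayered PCP and the hardness of hypergraph vertex cover. \emph{SIAM J. Comput.} 34, 2005.

\bibitem{E03} L.~Engebretsen. An explicit lower bound for TSP with distances one and two. \emph{Algorithmica} 35, 2003.

\bibitem{H01} J.~H\aa stad. Some optimal inapproximability results. \emph{J. ACM} 48, 2001.

\bibitem{KKO21} A.~R.~Karlin, N.~Klein and S.~Oveis Gharan. A (slightly) improved approximation algorithm for metric TSP. \emph{Proc. 53rd STOC}, 2021.

\bibitem{KLS15} M.~Karpinski, M.~Lampis and R.~Schmied. New inapproximability bounds for TSP. \emph{J. Comput. System Sci.} 81, 2015. arXiv:1303.6437.

\bibitem{L14} M.~Lampis. Improved inapproximability for TSP. \emph{Theory of Computing} 10, 2014.

\bibitem{NRT25} A.~Nagda, P.~Raghavan and A.~Thakurta. Reinforced generation of combinatorial structures: hardness of approximation. arXiv:2509.18057, 2025.

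\bibitem{PV06} C.~H.~Papadimitriou and S.~Vempala. On the approximability of the traveling salesman problem. \emph{Combinatorica} 26, 2006.

\bibitem{PY93} C.~H.~Papadimitriou and M.~Yannakakis. The traveling salesman problem with distances one and two. \emph{Math. Oper. Res.} 18, 1993.

\bibitem{R98} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.

\bibitem{S78} A.~I.~Serdyukov. On some extremal walks in graphs (in Russian). \emph{Upravlyaemye Sistemy} 17, 1978.

\bibitem{STV20} O.~Svensson, J.~Tarnawski and L.~A.~V\'egh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. \emph{J. ACM} 67, 2020.

\bibitem{T01} L.~Trevisan. Non-approximability results for optimization problems on bounded degree instances. \emph{Proc. 33rd STOC}, 2001.

\bibitem{V26} J.~Vygen. Better approximation guarantee for asymmetric TSP. arXiv:2603.14334, 2026.

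\end{thebibliography}

\end{document}
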